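\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bs}{\mathbf s}
\newcommand{\bn}{\mathbf n}
\newcommand{\bl}{\mathbf l}
\newcommand{\bk}{\mathbf k}
\newcommand{\bu}{\mathbf u}
\newcommand{\one}{\mathbf 1}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{ex}[lemma]{Example}

\begin{document}
\title[Halphen conditions and hypersurfaces of least degree]
{Halphen conditions and the least degree of a hypersurface containing a variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14H50, 14N05, 13D40, 13A35}

\begin{abstract}
We bound the least degree of a hypersurface containing a reduced subscheme of
$\pp^r$ of given degree, with the best possible constant in every dimension and
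codimension. In codimension two the constant comes from a zero of a Hermite
polynomial. As a consequence we find, for every $r\ge4$, the asymptotic value of
the maximal genus of curves of large degree lying on no hypersurface of degree $m$.
\end{abstract}


\maketitle
\tableofcontents

\section*{Introduction}

Let $X\subset\pp^r$ be a reduced subscheme of pure codimension $c$ and degree $s$.
We look for the best bound, in terms of $r$, $c$ and $s$, for the least degree of
a hypersurface containing $X$. The classical answer is a count of parameters. The
Hilbert function satisfies $h_X(m)\le s\binom{m+r-c}{r-c}$ (see \cite{Ch}), and this
gives a hypersurface of degree about $(r!\,s/(r-c)!)^{1/c}$. For curves, when
$r\ge3$, the count is attained by general lines \cite{HH}. When $2\dim X\ge r$,
however, it ignores the self-intersection of $X$.

The question is the first step of Halphen's theory in higher-dimensional spaces.
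Let $G_r(d,m)$ be the maximal genus of a smooth connected curve of degree $d$ in
$\pp^r$ which lies on no hypersurface of degree $m$. Curves of high genus lie on
surfaces of low degree \cite{CCD}, so for large $d$ one needs the least degree of a
surface lying on no such hypersurface. Di Gennaro \cite{DG2} bounds $G_r(d,m)$ by
means of a count of parameters and shows that, under a divisibility assumption,
his bound is sharp exactly when a certain surface exists. Results for quadrics and
cubics are in \cite{DG1} and \cite{DM}. Chiantini, Chiarli and Greco \cite{CCG}
refine genus bounds into bounds for the postulation of the nodes of a general
plane projection. They do so under Halphen's condition in $\pp^3$, and they point
out the lack of such a theory for $r\ge4$.

Our main result (Theorem \ref{main}) says that, in any characteristic and with no
assumption on its singularities, \emph{$X$ lies on a hypersurface of degree at
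most the largest real zero of the polynomial}
$$
P(x)=\sum_{0\le j\le r/c}\frac{(-s)^j}{j!}\,\frac{x^{r-jc}}{(r-jc)!},
$$
\emph{and $h^0(\II_X(m))\ge P(m+1)$ when $m+1$ exceeds this zero.} The count of
parameters corresponds to the first two terms. For every $r$ and $c<r$ the bound
for the degree is asymptotically attained by integral varieties
(Theorem \ref{sharp}). For instance, every surface of degree $s$ in $\pp^4$ lies on
a hypersurface of degree at most $\sqrt{(6+2\sqrt6)s}$, and $6+2\sqrt6$ cannot be
lowered. In codimension two the bound is at most $\sqrt{8(r-1)s}$, whereas the
count of parameters gives $\sqrt{r(r-1)s}$.

For curves we deduce (Theorem \ref{halphen}) that, as $m\to\infty$,
\begin{align*}
G_4(d,m)&\sim(3+\sqrt6)\,\frac{d^2}{m^2}&&\text{if } d/m^3\to\infty,\\
G_r(d,m)&\sim\frac{r!}{4}\,\frac{d^2}{m^{r-2}}&&\text{if } r\ge5
\text{ and } d\ge 2m^{r-1}/r!.
\end{align*}
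Thus $\pp^4$ is exceptional, since the second formula would give $6$ in place of
$3+\sqrt6$. We also get the corresponding bound for the postulation of the nodes.

Section 1 contains preliminaries. In Section 2 we bound the postulation of many
general linear spaces, which are allowed to meet. The Hilbert polynomial of such a
union is due to Derksen \cite{De}. Its Hilbert function is discussed in
\cite{CaCaG}, and the growth of its regularity in \cite{HHT} and \cite{OT}. We use
the Horace method of Hirschowitz (see \cite{HH}) on products of projective spaces.
The shape of the answer is that of Shearer's bound in the quantum local lemma
(\cite{SMLM}, \cite{HLSZ}), which guided us, although we use no result from these papers.

In Section 3 we pass from linear spaces to general translates of fixed varieties.
We exchange them one at a time, as in Lindeberg's proof of the central limit theorem.

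Section 4 contains the key step, which leads from many translates back to a single
variety. In characteristic $p$, a suitable collision of $q^c$ translates of $X$
contains the scheme defined by the Frobenius power $I_X^{[q]}$, and this ideal
remembers the postulation of $X$. Letting $q\to\infty$ removes all error terms, as
it does in the comparison of symbolic and ordinary powers in \cite{HoHu}.
Section 5 is devoted to curves.

\section{Preliminaries and known results}

The ground field $K$ is algebraically closed. Its characteristic is arbitrary,
except in Lemma \ref{cast} and in Section 5, where it is zero. We put
$R:=K[x_0,\dots,x_r]$.

For $\bs=(s_1,\dots,s_r)\in\mathbb R_{\ge0}^r$ we define polynomials $P_n(x,\bs)$ by
$$
\sum_{n}P_n(x,\bs)\,t^n=\exp\Big(xt-\sum_{c=1}^rs_ct^c\Big).
$$
Thus $P_0=1$, $P_n=0$ for $n<0$, and
\begin{equation}\label{rec}
\frac{\partial P_n}{\partial x}=P_{n-1},\qquad
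\frac{\partial P_n}{\partial s_c}=-P_{n-c},\qquad
nP_n=xP_{n-1}-\sum_c c\,s_cP_{n-c}.
\end{equation}

\begin{lemma}\label{rho}
The polynomial $P_r(x,\bs)$ has a real zero. If $\rho(\bs)$ is the largest one, then:
\begin{itemize}
\item[(a)] $x>\rho(\bs)$ if and only if $P_n(x,\bs)>0$ for all $0\le n\le r$;
\item[(b)] $0\le\rho(\bs')\le\rho(\bs)$ whenever $0\le\bs'\le\bs$ componentwise.
\end{itemize}
\end{lemma}

\begin{proof}
Increasing $x$ and decreasing $\bs$ multiplies the generating function by a series
with constant term $1$ and non-negative coefficients. This preserves the positivity
of $P_0,\dots,P_r$. Hence, for fixed $\bs$, they are all positive exactly on a
half-line $(\rho,\infty)$, and $\rho$ is non-decreasing in $\bs$. Since
$P_1=x-s_1$, we have $\rho\ge0$. At $x=\rho$ the values $P_0,\dots,P_r$ are
non-negative and one of them is zero. By the last formula in (\ref{rec}),
$P_{n-1}=0$ forces $P_n\le0$. Therefore $P_r(\rho,\bs)=0$.
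\end{proof}

We set $P_r^+:=P_r$ for $x>\rho(\bs)$ and $P_r^+:=0$ otherwise. If $s_c=s$ is the
only non-zero entry of $\bs$, then $P_r$ is the polynomial of the Introduction, and
by homogeneity $\rho(\bs)=\rho_{r,c}\,s^{1/c}$ for a constant $\rho_{r,c}>0$.

\begin{ex}\label{values}\rm
(i) If $2c>r$, then $\rho_{r,c}^c=r!/(r-c)!$.

(ii) Let $c=2$ and $s=1$. Then $r!P_r(x)=H_r(x/2)$, where $H_r$ is the Hermite
polynomial. So $\rho_{r,2}$ is twice the largest zero of $H_r$, which is at most
$\sqrt{2(r-1)}$. For $r=3,4,5$ the values of $\rho_{r,2}^2$ are $6$, $6+2\sqrt6$
and $10+2\sqrt{10}$.

(iii) In general $\rho_{r,c}<3r^{1-1/c}$. Indeed take $s=1$, $x=3r^{1-1/c}$ and
$\beta=2r^{-1/c}$. Then $x-c\beta^{1-c}\ge r\beta$, and (\ref{rec}) gives
inductively $P_n\ge\beta P_{n-1}>0$ for $1\le n\le r$.
\end{ex}

We shall use the following form of the Kleiman--Bertini theorem.

\begin{thm}[\cite{MS}]\label{tor}
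Let $\mathcal E,\mathcal F$ be coherent sheaves on $\pp^r$. For general $g\in GL_{r+1}$
one has $\mathcal Tor_i(g\mathcal E,\mathcal F)=0$ for all $i>0$.
\end{thm}

Now let $C\subset\pp^r$ be a smooth connected non-degenerate curve of degree $d$
and genus $g$, and let $e:=\max\{j\mid h^1(\OO_C(j))>0\}$. Let $N$ be the set of
nodes of a general plane projection of $C$, and let $\partial h_N$ be the first
difference of its Hilbert function. For $j\ge1$ define $\theta_j$ by
$$
h^0(\OO_C(j))=\theta_j\binom{j+1}2+j+1.
$$
The next lemma is a form of Castelnuovo's argument (compare \cite{EH}, \cite{DG2}).

\begin{lemma}\label{cast}
\begin{itemize}
\item[(a)] If $1\le i<j\le e+1$, then $\theta_i\le\theta_j$ and
$\partial h_N(d-2-j)\ge(\theta_i-1)j$.
\item[(b)] If $\theta_i\ge\theta>0$ for some $i\ge1$, then $g\le d^2/(2\theta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $a_j:=h^0(\OO_C(j))-h^0(\OO_C(j-1))-1$, so that
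$a_1+\dots+a_j=\theta_j\binom{j+1}2$. By \cite[Remark 1.1(iii)]{CCG} we have
$\partial h_N(d-2-j)=a_j-j$. A general hyperplane section imposes $a_j+1$
conditions on $|\OO_C(j)|$, and it is in uniform position with respect to this
series. Hence $a_{i+j}\ge\min\{d-1,a_i+a_j\}$. For $j\le e+1$ we have
$$
d-1-a_j=h^0(\omega_C(1-j))-h^0(\omega_C(-j))>0,
$$
and so $a_j\ge a_i+a_{j-i}$ for $0<i<j$. Summing over $i$ gives
$a_j\ge j\theta_{j-1}$, and (a) follows.

For (b) take $j=\max\{i,e+1\}$. Then $\theta_j\ge\theta$, and Riemann--Roch gives
$g=j(d-1)-\theta_j\binom{j+1}2\le jd-\theta j^2/2\le d^2/(2\theta)$.
\end{proof}

\section{Postulation of general linear spaces}

We need only the case of $\pp^r$, but the induction requires products
$$
Y=\pp^{n_1}\times\dots\times\pp^{n_t},\qquad \bn=(n_1,\dots,n_t),\quad n_i\ge0 .
$$
Multi-indices are compared componentwise, $|\bn|=\sum n_i$, and $\one_i$,
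$\one_\tau$ denote unit vectors. For $0\ne\tau\le\bn$, a {\it subspace of type
$\tau$} is a product of linear spaces of codimensions $\tau_1,\dots,\tau_t$. Let
$f_\bn(\bk,\bu)$ be the dimension of the space of forms of multidegree $\bk$
vanishing on a general union of $u_\tau$ subspaces of type $\tau$, for all $\tau$.
Entries $u_\tau$ with $\tau\not\le\bn$ are ignored. For special positions of the
subspaces the dimension can only increase.

For a point $z=(x,w)$ with real coordinates $x_i\ge0$ and $w_\tau\ge0$ put
$$
P_\bn(z):=\exp\Big(-\sum_\tau w_\tau\,\partial_x^\tau\Big)\prod_i\frac{x_i^{n_i}}{n_i!},
\qquad
\Omega_\bn:=\{z\mid P_\bl(z)>0\text{ for all }0\le\bl\le\bn\}.
$$
Then $\partial P_\bn/\partial x_i=P_{\bn-\one_i}$ and
$\partial P_\bn/\partial w_\tau=-P_{\bn-\tau}$. For $t=1$ these are the polynomials
of Section 1. Finally, writing $\lambda^\tau=\prod\lambda_i^{\tau_i}$, put
$$
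\varphi_\bn(z):=\limsup\ \lambda^{-\bn}
f_\bn\big((\lfloor\lambda_ix_i\rfloor)_i,(\lfloor\lambda^\tau w_\tau\rfloor)_\tau\big).
$$
Here $\lambda_1,\dots,\lambda_t$ tend to infinity {\it independently}.

If $n_i\ge1$, restriction to a general hyperplane of the $i$-th factor gives
\begin{equation}\label{hyp}
0\le f_\bn(\bk,\bu)-f_\bn(\bk-\one_i,\bu)\le f_{\bn-\one_i}(\bk,\bu).
\end{equation}
Moreover one subspace of type $\tau$ imposes $O(\lambda^{\bn-\tau})$ conditions. So,
on bounded sets, the expression under the $\limsup$ changes by $O(|z-z'|)+o(1)$ when
$z$ is replaced by $z'$. In particular $\varphi_\bn$ is locally Lipschitz. We use
this estimate freely.

\begin{prop}\label{linear}
One has $\varphi_\bn\le P_\bn$ on $\Omega_\bn$, and $\varphi_\bn=0$ outside $\Omega_\bn$.
\end{prop}

\begin{proof}
We use induction on $|\bn|$ and, for fixed $|\bn|$, on $\sum_i\max\{n_i-1,0\}$. The
case $\bn=0$ is trivial, so let $\bn\neq0$. The first assertion follows from the
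second: increasing $w_\bn$ by $P_\bn(z)$ makes $P_\bn$ vanish, and a subspace of
type $\bn$ is a point, which imposes at most one condition.

Let $z\notin\Omega_\bn$. We use a further induction on the number of non-zero
$w_\tau$. If there are none, then $\varphi_\bn(z)=\prod x_i^{n_i}/n_i!=0$. Otherwise
fix $\tau$ with $w_\tau>0$, and choose $i$ with $\tau_i\ge1$ according to the
following cases:
\begin{itemize}
\item[(I)] $\tau=\one_i$;
\item[(II)] $|\tau|\ge2$ and $\tau_j=n_j=1$ for some $j$; here we take $i\ne j$;
\item[(III)] neither of the above; here any choice has $n_i\ge2$.
\end{itemize}
From now on only $x_i$ and $w_\tau$ vary. We already know that $\varphi_\bn$ vanishes
at a point outside $\Omega_\bn$ if $w_\tau=0$ or $x_i=0$. It also vanishes if
$P_\bl\le0$ for some $\bl\le\bn$ with $\bl\ne\bn$. Indeed choose $j$ with
$\bl\le\bn-\one_j$. Then $\varphi_{\bn-\one_j}=0$ by induction, and
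$f_\bn(\bk,\bu)\le(k_j+1)f_{\bn-\one_j}(\bk,\bu)$ by (\ref{hyp}).

Call a point {\it regular} if $P_\bn=0$ there and none of these three situations
occurs. Lowering $w_\tau$ as far as possible without entering $\Omega_\bn$ does not
decrease $\varphi_\bn$. Hence it is enough to treat regular points.
\smallskip

{\it Claim. Let $z$ be regular and let $v:=P_{\bn-\one_i}(z)/P_{\bn-\tau}(z)$. Then
$$
\varphi_\bn(x,w)\le\varphi_\bn(x-\delta\one_i,\,w-\delta v\one_\tau)+O(\delta^2)
\qquad(\delta\to0^+).
$$}

Assume the Claim. Near a regular point the curve $P_\bn=0$ is a smooth graph with
$dw_\tau/dx_i=v>0$. Follow it from $z$ while $x_i$ decreases. Both coordinates
decrease, so we reach a first non-regular point, where $P_\bn=0$ and hence
$\varphi_\bn=0$. Along this arc $\varphi_\bn$ is a Lipschitz function of $x_i$ on
compact regular subarcs, and by the Claim its derivative is $\le0$ wherever it
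exists. By continuity $\varphi_\bn(z)=0$.

To prove the Claim put $\tau':=\tau-\one_i$. Let $\ell:=1$ in cases (I) and (II), let
$\ell:=\lfloor\sqrt{\lambda_i}\rfloor$ in case (III), and let
$M:=\lfloor v\ell\lambda^{\tau'}\rfloor$. We show that
\begin{equation}\label{step}
f_\bn(\bk,\bu)\le f_\bn(\bk-\ell\one_i,\bu-M\one_\tau)
+\big(O(\delta)+o(1)\big)\,\ell\,\lambda^{\bn-\one_i}
\end{equation}
uniformly when the point $\big((k_j/\lambda_j),(u_\sigma/\lambda^\sigma)\big)$ is within
$O(\delta)$ of $z$. Applying (\ref{step}) $\lfloor\delta\lambda_i/\ell\rfloor$ times
gives the Claim.
\smallskip

{\it Case} (I). Here $v=M=1$, and it suffices to divide by the equation of one
subspace of type $\tau$.
\smallskip

In the other two cases let $y_0,\dots,y_{n_i}$ be general coordinates on the $i$-th
factor and let $H:=\{y_0=0\}\subset Y$. We specialize $M$ subspaces of type $\tau$.
The others stay general, and we call them {\it fixed}. Let
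$\Lambda'_1,\dots,\Lambda'_M$ be general subspaces of $H$ of type $\tau'$.
\smallskip

{\it Case} (II). Specialize to the $\Lambda_a'$ and restrict to $H$. The kernel has
dimension $f_\bn(\bk-\one_i,\bu-M\one_\tau)$, and the image has dimension at most
$f_{\bn-\one_i}(\bk,\bu-M\one_\tau+M\one_{\tau'})$. Since $\tau'_j=n_j=1$, the operator
$\partial_x^{2\tau'}$ kills $P_{\bn-\one_i}$. Therefore
$$
P_{\bn-\one_i}(x,w+v\one_{\tau'})=P_{\bn-\one_i}(z)-vP_{\bn-\tau}(z)=0 .
$$
By induction $\varphi_{\bn-\one_i}$ vanishes at this point, and (\ref{step}) follows.
\smallskip

{\it Case} (III). Choose general $b_1,\dots,b_M\in K$. Let
$\Lambda_a(\epsilon)\subset Y$ be the subspace of type $\tau$ defined by
$y_0=\epsilon b_ay_1$ together with the equations of $\Lambda'_a$ in $H$, which do
not involve $y_0$. Let $W$ be the space of forms of multidegree $\bk$ vanishing on
the fixed subspaces. Those divisible by $y_0^\ell$ form a subspace of dimension
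$f_\bn(\bk-\ell\one_i,\bu-M\one_\tau)$. It has a complement $W'$ with a basis
$$
F_\beta=y_0^{j_\beta}G_\beta+(\text{higher powers of }y_0),\qquad j_\beta<\ell,
$$
whose initial terms $y_0^{j_\beta}G_\beta$ are linearly independent. Let $W_0$ be
the span of these terms. Each $G_\beta$ is a form on $H$ vanishing on the traces of
the fixed subspaces.

The forms $\epsilon^{-j_\beta}F_\beta(\epsilon y_0,y_1,\dots)$ tend to the initial
terms as $\epsilon\to0$. So, for general $\epsilon$, the $\Lambda_a(\epsilon)$ impose
on $W'$ at least as many conditions as the $\Lambda_a(1)$ impose on $W_0$. The error
in (\ref{step}) is therefore at most the dimension of the space of forms
$\sum_{j<\ell}y_0^jA_j\in W_0$ vanishing on all $\Lambda_a(1)$. Send such a form to
$$
\sum_{j<\ell}b^jy_1^jA_j ,
$$
where $b$ is an affine coordinate on a new factor $\pp^1$. This map is injective. Its
values are forms of multidegree $(\ell-1,\bk)$ on $\pp^1\times H$. They vanish on
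the products of $\pp^1$ with the traces of the fixed subspaces, and on the $M$
subspaces $\{b_a\}\times\Lambda_a'$. All these subspaces are general of their types.

The induction hypothesis applies to $\bn':=(1,\bn-\one_i)$, because $n_i\ge2$. Use
the scale $\lambda_0:=\ell$ on the new factor. Our data are then within
$O(\delta)+o(1)$ of the point $z'$ with degrees $(1,x)$, weight $w_\sigma$ for the
type $(0,\sigma)$, and weight $v$ for the type $(1,\tau')$. Again
$$
P_{\bn'}(z')=P_{\bn-\one_i}(z)-vP_{\bn-\tau}(z)=0 .
$$
Hence $\varphi_{\bn'}(z')=0$, and (\ref{step}) follows.
\end{proof}

\section{Postulation of general translates}

Let $\cZ=(Z_1,\dots,Z_u)$ be a list of reduced equidimensional proper subschemes of
$\pp^r$. We denote by $f(k,\cZ)$ the dimension of the space of forms of degree $k$
vanishing on $g_1Z_1\cup\dots\cup g_uZ_u$, for general $g_j\in GL_{r+1}$. It is the
minimum of this dimension over all choices of the $g_j$.

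\begin{rem}\label{cone}\rm
Let $Z$ be reduced of pure codimension $c$ and degree $d$. Under a suitable
one-parameter subgroup of $GL_{r+1}$, the flat limit $Z_0$ of $Z$ has as its cycle a
sum of $d$ distinct linear spaces. Indeed choose coordinates such that
$A=\{x_{c+1}=\dots=x_r=0\}$ meets $Z$ transversally in $d$ points, and dilate
$x_{c+1},\dots,x_r$. The limit contains the joins of these points with
$\{x_0=\dots=x_c=0\}$, and they account for the whole degree.
\end{rem}

\begin{prop}\label{upper}
Fix $E$, $x>0$ and $\bs$, and let $\lambda\to\infty$. Let $\cZ=\cZ_\lambda$ be a list
whose members have degree at most $E$. Assume that, for each $c$, those of
codimension $c$ have total degree $(s_c+o(1))\lambda^c$. If $k=(x+o(1))\lambda$, then
$$
f(k,\cZ)\le\big(P_r^+(x,\bs)+o(1)\big)\lambda^r .
$$
\end{prop}

\begin{proof}
Let $Z_j$ have degree $d_j$ and codimension $c_j$. Let $\cZ^{(j)}$ be the list
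obtained by replacing each $Z_i$ with $i>j$ by $d_i$ separate members, each a linear
space of codimension $c_i$. So $\cZ^{(u)}=\cZ$, while Proposition \ref{linear}
applies to $\cZ^{(0)}$.

Fix $j$. Let $J$ be the ideal of the union of general translates of the members of
$\cZ^{(j)}$ other than $Z_j$. Let $\mu_j(l)$ be the rank of the restriction of $J_l$
to a general linear space of codimension $c_j$. It is non-decreasing in $l$, and
$$
f(l,\cZ^{(j-1)})\ge\dim J_l-d_j\mu_j(l).
$$
On the other hand, take a general translate of the union of $d_j$ linear spaces
given by Remark \ref{cone}. Each of its components is a general linear space. For
each component there is a form of degree $E$ which is non-zero on it and vanishes
on the others. Multiplying $J_{l-E}$ by these forms, we see that the union imposes
at least $d_j\mu_j(l-E)$ conditions on $J_l$. By semicontinuity so does a general
translate of $Z_j$, that is,
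$$
f(l,\cZ^{(j)})\le\dim J_l-d_j\mu_j(l-E).
$$
Therefore
$$
f(l,\cZ)-f(l,\cZ^{(0)})\le E\sum_j\big(\mu_j(l)-\mu_j(l-E)\big).
$$
Sum this over $l=k+E,k+2E,\dots,k+\lfloor\sqrt\lambda\rfloor E$. The right-hand side
telescopes to at most $\sum_jO(\lambda^{r-c_j})=O(\lambda^r)$. So for one of these
values of $l$ we have
$$
f(k,\cZ)\le f(l,\cZ)\le f(l,\cZ^{(0)})+O(\lambda^{r-1/2}).
$$
Since $l=(x+o(1))\lambda$, Proposition \ref{linear} concludes the proof.
\end{proof}

For the opposite inequality we need an upper bound for the number of conditions
imposed by one more translate.

\begin{lemma}\label{restr}
Let $X\subset\pp^r$ be integral, of codimension $c$ and degree $d$. There are
constants $a,B\ge0$, depending only on $X$, with the following property. For every
closed subscheme $T$ and every $k\ge1$, a general translate of $X$ imposes at most
$$
d\,h^0\big(\Lambda,\II_{T\cap\Lambda,\Lambda}(k+a)\big)+Bk^{r-c-1}
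$$
conditions on $H^0(\II_T(k))$, where $\Lambda$ is a general linear space of
codimension $c$.
\end{lemma}

\begin{proof}
The restriction to $gX$ factors through $H^0(\OO_{gX}\otimes\II_T(k))$, so it is
enough to bound this space. Let $(X_t)$ be the flat family of Remark \ref{cone}. The
sheaf $\OO_{X_0}$ has a finite filtration with quotients $\OO_{V_\nu}(a_\nu)$, where
the $V_\nu$ are integral. Exactly $d$ of them have dimension $r-c$, and these are
linear. The others have smaller dimension.

Take $g$ general. By Theorem \ref{tor} the translated filtration remains exact after
tensoring with $\II_T$, and its quotients become
$\II_{T\cap gV_\nu,\,gV_\nu}(a_\nu)$. This gives the required bound for
$h^0(\OO_{gX_0}\otimes\II_T(k))$, with any integer $a\ge\max\{0,a_\nu\}$. Moreover
$\mathcal Tor_1(\OO_{gX_0},\II_T)=0$, so the sheaves $\OO_{gX_t}\otimes\II_T$ form a
flat family near $t=0$. By semicontinuity the bound holds for $gX_t$ with $t$
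general, and this is a general translate of $X$.
\end{proof}

\begin{prop}\label{lower}
In Proposition \ref{upper}, assume that the members of the lists are taken from a
fixed finite set of integral varieties. Then
$f(k,\cZ)=\big(P_r^+(x,\bs)+o(1)\big)\lambda^r$.
\end{prop}

\begin{proof}
We may assume $x>\rho(\bs)$, and we need only the lower bound. Add the general
translates one at a time. At a given stage let $T$ be the union of those already
added, and let $s'_c\lambda^c$ be the total degree of those of codimension $c$. Then
$\bs'\le\bs+o(1)$. By Lemma \ref{rho} and continuity, for large $\lambda$ we have
$P_n(x,\bs')>0$ for all $0\le n\le r$.

Let the next member $X$ have codimension $c$ and degree $d$, and let
$\Lambda\cong\pp^{r-c}$ be general. A member of $T$ of codimension $c'$ misses
$\Lambda$ if $c'>r-c$. Otherwise, by Bertini's theorem, it cuts on $\Lambda$ a reduced
subscheme of codimension $c'$ and of the same degree. The stabilizer of $\Lambda$
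induces all its projectivities and can be applied to each member separately. So these
sections are general translates in $\Lambda$. By Proposition \ref{upper} on $\Lambda$
and Lemma \ref{restr}, the new translate imposes at most
$$
d\,\big(P_{r-c}(x,\bs')+o(1)\big)\lambda^{r-c}
$$
conditions (for $c=r$ this is trivial). The term $o(1)$ is uniform over all stages.
Indeed a sequence of exceptions would have a subsequence along which $\bs'$
converges, against Proposition \ref{upper}.

This step increases $s'_c$ by $d\lambda^{-c}$. By (\ref{rec}), the above bound is the
resulting decrease of $\lambda^rP_r(x,\bs')$, up to $o(\lambda^{r-c})$. There are
$O(\lambda^c)$ steps of codimension $c$. So the total number of conditions is at most
$\big(P_r(x,0)-P_r(x,\bs)+o(1)\big)\lambda^r$. Since
$\dim R_k=(P_r(x,0)+o(1))\lambda^r$, we are done.
\end{proof}

\section{Frobenius powers and hypersurfaces of least degree}

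Assume for the moment that $K$ has characteristic $p>0$, and let $q$ be a power of
$p$. For a homogeneous ideal $I\subset R$, let $I^{[q]}$ be the ideal generated by the
$q$-th powers of its elements.

\begin{rem}\label{frob}\rm
The ring $R$ is free over its subring of $q$-th powers. A basis is given by the
monomials $\mu$ whose exponents are all less than $q$, and
$$
I^{[q]}=\bigoplus_\mu\ \mu\cdot\{F^q\mid F\in I\}.
$$
This has the following consequences:
\begin{itemize}
\item[(i)] $(I\cap J)^{[q]}=I^{[q]}\cap J^{[q]}$;
\item[(ii)] if $I$ is prime, then $I^{[q]}$ is $I$-primary, because for $G\notin I$
multiplication by $G^q$ is injective on $R/I^{[q]}$;
\item[(iii)] if $k=q(m+1)-1$, then $\dim (I^{[q]})_k\le q^r\dim I_m$. Indeed exactly
$q^r$ of the $\mu$ have degree congruent to $k$ modulo $q$, and each of them
contributes $\dim I_j$ for some $j\le m$.
\end{itemize}
\end{rem}

\begin{lemma}\label{collision}
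Let $X\subset\pp^r$ be integral of codimension $c$, with ideal $I$. There are $q^c$
matrices $g_a(\epsilon)\in GL_{r+1}(K[\epsilon])$ with the following property: if
$F_\epsilon\in K[\epsilon]\otimes R_k$ vanishes on every $g_a(\epsilon)X$, identically
in $\epsilon$, then $F_0\in I^{[q]}$.
\end{lemma}

\begin{proof}
Choose affine coordinates $x_1,\dots,x_r$ centered at a smooth point $\xi$ of $X$, in
which the tangent space is $\{x_1=\dots=x_c=0\}$. Identify $\mathbb A^c$ with the span
of the first $c$ axes. For $a\in\mathbb F_q^c$ let $g_a(\epsilon)$ be the translation
by $\epsilon a$.

Let $A$ be the coordinate ring of the affine part $X^\circ$ of $X$. Regard
$F_\epsilon(x+y)$ as an element of $A[\epsilon][y_1,\dots,y_c]$, and divide it by the
monic polynomials
$$
y_i^q-\epsilon^{q-1}y_i=\prod_{b\in\mathbb F_q}(y_i-\epsilon b),\qquad i=1,\dots,c.
$$
The remainder has degree less than $q$ in each $y_i$, and it vanishes at all the
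points $y=\epsilon a$. Since $A[\epsilon]$ is a domain, the remainder is zero. Setting
$\epsilon=0$ we get
\begin{equation}\label{box}
F_0(x+y)\in(y_1^q,\dots,y_c^q)\,A[y].
\end{equation}

The map $\psi\colon X^\circ\times\mathbb A^c\to\mathbb A^r$, $(x,y)\mapsto x+y$, is
\'etale at $(\xi,0)$. Near this point $\psi^{-1}(X^\circ)$ is smooth of dimension $r-c$
and contains $X^\circ\times0$, so the two coincide. Thus, locally, $I$ pulls back to
$(y_1,\dots,y_c)$ and $I^{[q]}$ pulls back to $(y_1^q,\dots,y_c^q)$. By (\ref{box}) and
faithful flatness, $F_0$ lies in the localization of $I^{[q]}$ at $\xi$. Since
$I^{[q]}$ is $I$-primary, $F_0\in I^{[q]}$.
\end{proof}

We return to an arbitrary characteristic.

\begin{thm}\label{main}
Let $X\subsetneq\pp^r$ be a reduced closed subscheme, and let $s_c$ be the sum of the
degrees of its irreducible components of codimension $c$. Then:
\begin{itemize}
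\item[(a)] $h^0(\II_X(m))\ge P_r^+(m+1,\bs)$ for every $m\ge0$;
\item[(b)] $h^0(\II_X(m))>0$ for $m=\lfloor\rho(\bs)\rfloor$.
\end{itemize}
In particular, if $X$ has pure codimension $c$ and degree $s$, it lies on a
hypersurface of degree at most $\rho_{r,c}\,s^{1/c}$.
\end{thm}

\begin{proof}
Clearly (a) implies (b). Assume first that $K$ has characteristic $p>0$. Let $X_i$ be
the components of $X$, let $I_i$ be their ideals and $c_i$ their codimensions, and put
$I:=\bigcap I_i$. Let $\cZ_q$ be the list containing $q^{c_i}$ copies of each $X_i$,
and put $k:=q(m+1)-1$.

Apply Lemma \ref{collision} to each $X_i$. Let $L\subset K[\epsilon]\otimes R_k$ be the
module of forms vanishing on all the resulting translates. It is the kernel of a map
of free $K[\epsilon]$-modules, hence a direct summand. Evaluating this map at a
general $\epsilon\in K$, we see that $L$ has rank at least $f(k,\cZ_q)$. So the forms
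$F_0$, for $F_\epsilon\in L$, fill a space of dimension at least $f(k,\cZ_q)$. They
lie in $\bigcap I_i^{[q]}=I^{[q]}$. By Remark \ref{frob}(iii) and by Proposition
\ref{lower} with $\lambda=q$,
$$
\dim I_m\ \ge\ q^{-r}\dim(I^{[q]})_k\ \ge\ q^{-r}f(k,\cZ_q)\ =\ P_r^+(m+1,\bs)+o(1).
$$
Letting $q\to\infty$ proves (a).

In characteristic zero, define $I$ and the $I_i$ over a finitely generated subring of
$K$. After inverting one element we may assume that $R/I$ and the $R/I_i$ are flat
over it. We may also assume that the geometric fibres of $R/I$ are reduced, with the
fibres of the $I_i$ as their distinct minimal primes. Passing to a geometric fibre
over a closed point then preserves $\bs$ and $\dim I_m$, and we conclude by the
previous case.
\end{proof}

From Example \ref{values} we get at once:

\begin{corol}\label{cor}
Let $X\subset\pp^r$ be reduced, of pure codimension $c$ and degree $s$. Then $X$ lies
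on a hypersurface of degree at most:
\begin{itemize}
\item[(a)] $\sqrt{(6+2\sqrt6)s}$, if $X$ is a surface in $\pp^4$;
\item[(b)] $\sqrt{8(r-1)s}$, if $c=2$;
\item[(c)] $3r^{1-1/c}s^{1/c}$, in all cases.
\end{itemize}
\end{corol}

By Proposition \ref{linear}, general linear spaces attain the bound of Theorem
\ref{main}(a) up to $o(m^r)$. We now show that the constant $\rho_{r,c}$ cannot be
improved even for integral varieties.

\begin{thm}\label{sharp}
Fix $1\le c<r$ and $0<\eta<1$, and put $n:=r-c$. For every large $s$ there is a
quotient bundle $Q$ of $R_1\otimes\OO_{\pp^1}$, of rank $n$ and degree $s$, such that
the image of $\pp(Q)\to\pp^r$ lies on no hypersurface of degree at most
$(1-\eta)\rho_{r,c}\,s^{1/c}$. This image is an integral variety of codimension $c$
and degree at most $s$.
\end{thm}

\begin{proof}
Call {\it chain} a sequence of $n$-planes in which any two consecutive ones contain
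a common $(n-1)$-plane. Any two $n$-planes are the ends of a chain with at most $n$
intermediate terms. Fix $E$ so large that $(E/(E+n))^{1/c}>1-\eta/2$, and let $Z$ be
the union of a chain of $E$ distinct $n$-planes. Let $T$ be the union of
$\lfloor s/(E+n)\rfloor$ general translates of $Z$, and put $\lambda:=s^{1/c}$.

By Proposition \ref{upper}, $h^0(\II_T(k))=o(\lambda^r)$ for
$k=\lfloor(1-\eta/2)\rho_{r,c}\lambda\rfloor$. A non-zero form of degree
$m:=\lfloor(1-\eta)\rho_{r,c}\lambda\rfloor$ in $I_T$ would give
$h^0(\II_T(k))\ge\binom{k-m+r}r$. Hence $h^0(\II_T(m))=0$ for large $s$.

Now $T$ is contained in the union of a chain $\Lambda_1,\dots,\Lambda_s$. Choose
$(n-1)$-planes $L_0,\dots,L_s$ with $L_{i-1},L_i\subset\Lambda_i$, and in each
$\Lambda_i$ choose a pencil of hyperplanes containing $L_{i-1}$ and $L_i$. These pencils
form a connected cycle of $s$ lines in the Grassmannian $\mathbb G$ of
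$(n-1)$-planes. It is the image of a tree of smooth rational curves, some of which may
be contracted. Since $T_{\mathbb G}$ is globally generated, this map deforms to a map
$\pp^1\to\mathbb G$ of degree $s$ \cite[II.7.6]{Ko}. Let $Q$ be the corresponding
quotient bundle.

If the varieties swept out by the general members of this deformation lay on
hypersurfaces of degree $m$, a limit of these would contain $T$, which is
impossible. Finally, the image of $\pp(Q)$ has dimension $n$ because the map to
$\mathbb G$ is not constant, and its degree is at most $\deg Q=s$.
\end{proof}

\section{Halphen conditions in $\pp^r$ and postulation of nodes}

Fix $r\ge4$ and put $\sigma_r:=\rho_{r,r-2}^{\,2-r}$. By Example \ref{values},
$$
\sigma_4=\frac1{6+2\sqrt6}=\frac{3-\sqrt6}6,\qquad
\sigma_r=\frac2{r!}\quad\text{for }r\ge5 .
$$
By Theorems \ref{main} and \ref{sharp}, the least degree of an integral surface in
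$\pp^r$ lying on no hypersurface of degree $m$ is $(\sigma_r+o(1))m^{r-2}$. Here and
below all limits are taken for $m\to\infty$. We keep the notation of Lemma \ref{cast}.

\begin{prop}\label{theta}
Let $C\subset\pp^r$ be a smooth connected curve lying on no hypersurface of degree $m$.
\begin{itemize}
\item[(a)] If $r\ge5$, then $\theta_m\ge(\sigma_r-o(1))m^{r-2}$.
\item[(b)] If $r=4$, $i\le e+1$, $6m^2i<d$ and $i/m\to\infty$, then
$\theta_i\ge(\sigma_4-o(1))m^2$.
\end{itemize}
\end{prop}

\begin{proof}
Part (a) is the inequality $h^0(\OO_C(m))\ge\binom{m+r}r$.

For (b) we may assume $\theta_i<m^2/10$, because $\sigma_4<1/10$. By Lemma \ref{cast}(a),
$$
h^0(\OO_C(2m))\le\big(\tfrac15+o(1)\big)m^4,\qquad
h^0(\OO_C(3m))\le\big(\tfrac9{20}+o(1)\big)m^4 .
$$
Since $\dim R_{2m}\ge\frac23m^4$, a non-zero form $F\in I_C$ of least degree has degree
$t$ with $m<t\le2m$. It is irreducible. Next,
$\dim(R/F)_{3m}\ge m\binom{2m+3}3\ge\frac43m^4$, so $I_C$ contains a form $G$ of degree
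$3m$ which is not a multiple of $F$.

Let $S$ be a reduced irreducible component of $\{F=G=0\}$ containing $C$, and let
$s\le6m^2$ be its degree. The surface $S$ lies on no hypersurface of degree $m$, so
Corollary \ref{cor}(a) gives $s>\sigma_4m^2$. Since $is<d$, B\'ezout's theorem shows
that every form of degree $i$ vanishing on $C$ vanishes on $S$. Hence
$h^0(\OO_C(i))\ge h_S(i)$.

It remains to bound $h_S(i)$. Project $S$ onto $\pp^2$ by general coordinates
$x_0,x_1,x_2$. A general fibre consists of $s$ points in a plane complete
intersection of type $(t,3m)$, so it imposes independent conditions in degree $5m$.
Choose $s$ forms of degree $5m$ which are independent on a general fibre. In $R/I_S$
they are linearly independent over $K[x_0,x_1,x_2]$. Therefore
$$
h_S(i)\ge s\binom{i-5m+2}2=(1-o(1))\,s\binom{i+1}2,
$$
and (b) follows.
\end{proof}

\begin{thm}\label{halphen}
Fix $r\ge4$ and let $m\to\infty$. Assume $d/m^3\to\infty$ if $r=4$, and
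$d\ge2m^{r-1}/r!$ if $r\ge5$. Then
$$
G_r(d,m)=(1+o(1))\,\frac{d^2}{2\sigma_rm^{r-2}} .
$$
\end{thm}

\begin{proof}
For $r\ge5$ the upper bound follows from Proposition \ref{theta}(a) and Lemma
\ref{cast}(b). For $r=4$ take $i:=\lfloor\sqrt{d/m}\rfloor$, so that $i/m\to\infty$ and
$im^2=o(d)$. If $i\le e+1$ we use Proposition \ref{theta}(b) and Lemma \ref{cast}(b).
Otherwise $\OO_C(i)$ is non-special, and $g\le id=o(d^2/m^2)$.

For the lower bound apply Theorem \ref{sharp} with $n=2$. We find an even integer
$s=2a=(\sigma_r+o(1))m^{r-2}$ and a quotient $Q$ of degree $s$ for which
$R_m\to H^0(\operatorname{Sym}^mQ)$ is injective. The bundle $Q$ is a specialization of
$\OO(a)^2$, and its sections extend to this deformation because $H^1(Q)=0$.
Injectivity is an open condition. So $r+1$ general sections of $\OO(a,1)$ on
$\pp^1\times\pp^1$ induce an injection $R_m\to H^0(\OO(ma,m))$.

Put $\nu:=\max\{m+1,\lfloor d/s\rfloor\}$ and $b:=d-a\nu$. Our assumptions give
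$\nu=(1+o(1))d/s$ and $b=(1+o(1))d/2$. Let $C$ be a smooth connected curve in
$|\OO(b,\nu)|$. The $r+1$ general sections embed it in $\pp^r$ with degree
$a\nu+b=d$. Since $\nu>m$, no non-zero section of $\OO(ma,m)$ vanishes on $C$, so $C$
lies on no hypersurface of degree $m$. Its genus is
$(b-1)(\nu-1)=(1+o(1))d^2/(2s)$.
\end{proof}

\begin{corol}
Under the assumptions of Theorem \ref{halphen}, let $C\subset\pp^r$ be a smooth
connected curve of degree $d$ lying on no hypersurface of degree $m$. Let
$m<j\le e+1$, and if $r=4$ assume $j/m\to\infty$. Then
$$
\partial h_N(d-2-j)\ge(\sigma_r-o(1))\,m^{r-2}\,j ,
$$
and the constant $\sigma_r$ is the best possible.
\end{corol}

\begin{proof}
Apply Lemma \ref{cast}(a) and Proposition \ref{theta}, with $i=m$ if $r\ge5$ and
$i=\min\{j-1,\lfloor\sqrt{d/m}\rfloor\}$ if $r=4$. For sharpness take the curves
constructed above, with $d$ so large that $j<\nu$ and $ja<b$. Then $j\le e+1$ by
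adjunction, and $h^0(\OO_C(l))=(la+1)(l+1)$ for $0\le l\le j$. Hence
$\partial h_N(d-2-j)=(s-1)j$.
\end{proof}

\begin{rem}\rm
Theorem \ref{halphen} gives only the leading term of $G_r(d,m)$. In $\pp^4$ it leaves
open the degrees $d$ comparable with $m^3$. In that range the B\'ezout argument of
Proposition \ref{theta} fails, and we do not know the asymptotic value of $G_4(d,m)$.
\end{rem}

\end{document}
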